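# Iterated monodromy groups of Thurston maps with hyperbolic orbifold are weakly regular branch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the iterated monodromy group of every Thurston map with hyperbolic orbifold is weakly regular branch, and that all its proper quotients are virtually nilpotent. We determine when these groups are just non-solvable, answering a question of Bartholdi, Grigorchuk and Nekrashevych, and we prove a conjecture of Fariña-Asategui and Merladet Urigüen on virtual retracts. We also show that, in characteristic zero, a geometric iterated Galois group has Hausdorff dimension zero only for power, Chebyshev and Lattès maps.

## 1. Introduction

A *Thurston map* is an orientation-preserving branched covering $f:S^2\to S^2$ of degree $d\ge2$ whose postcritical set $P$ is finite. Postcritically finite (PCF) rational maps are the main examples. The group $\pi_1(S^2\setminus P)$ acts on the tree of iterated preimages of a base point, and its image is the *iterated monodromy group* $\mathrm{IMG}(f)$. The group induced on level $n$ is the monodromy group $\mathrm{Mon}(f^n)$.

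For $p\in P$, let $\nu(p)\in\mathbb N\cup\{\infty\}$ be the least common multiple of the local degrees $\deg(f^n,q)$ with $f^n(q)=p$. Then $2-\sum_p(1-1/\nu(p))\le0$. The orbifold of $f$ is *Euclidean* if equality holds, and *hyperbolic* otherwise. The rational maps with Euclidean orbifold are, up to conjugacy, the maps $z^{\pm d}$, the Chebyshev maps $\pm T_d$, and the Lattès maps [DH].

Identify the tree with the set $X^*$ of words over a $d$-letter alphabet. Write $v*g$ for the automorphism that acts as $g$ below the vertex $v$ and trivially elsewhere. The rigid stabilizer $\mathrm{rist}(v)$ in a group $G$ consists of the elements of $G$ of this form. A level-transitive self-similar group $G$ is:

- *weakly branch* if $\mathrm{rist}(v)\neq1$ for all $v$;
- *weakly regular branch* over a subgroup $K\ne1$ if $x*K\le K$ for all $x\in X$;
- *regular branch* if such a $K$ can be chosen of finite index.

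### Previous results

Maps with hyperbolic orbifold are expected to give groups whose closures are weakly branch; see [FM, §1]. This has been proved for particular families.

For the discrete group, Grigorchuk and Żuk [GZ] treated $z^2-1$, and Bartholdi and Nekrashevych [BN] treated quadratic polynomials. Hlushchanka and Meyer [HM] gave a regular branch example whose Julia set is the sphere. Peng [Pe] treated quadratic rational maps without periodic critical points.

For the closure, there are results of Pink [Pi] for quadratic polynomials, of Adams and Hyde [AH] for unicritical polynomials, and of Hlushchanka, Lukina and Wardell [HLW] for a class of cubic polynomials. Positive Hausdorff dimension is also known for certain polynomials with prescribed monodromy [BKN], and for polynomials whose finite critical points all wander [Z].

Proper quotients are known to be virtually nilpotent for $z^2-1$ [F] and for a related family [RT].

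### New results

**Theorem A.** *Let $f$ be a Thurston map with hyperbolic orbifold, and let $G=\mathrm{IMG}(f)$. Then:*

1. *$G$ is weakly regular branch over a normal subgroup;*
2. *every proper quotient of $G$ is virtually nilpotent;*
3. *every normal subgroup of $G$ is finitely generated.*

The theorem concerns the discrete group, in every degree, and it includes obstructed maps. Its hypothesis is necessary, since a Euclidean orbifold gives a virtually abelian group. The word "weakly" cannot be omitted, as $z^2-1$ shows.

A group is *just non-solvable* if it is not solvable but all its proper quotients are. In 2002, Bartholdi, Grigorchuk and Nekrashevych asked when the iterated monodromy group of a rational map has this property. It is the second of their questions on these groups in [BGN].

**Theorem B.** *For a Thurston map $f$, the group $\mathrm{IMG}(f)$ is just non-solvable if and only if $f$ has hyperbolic orbifold and $\mathrm{Mon}(f)$ is solvable.*

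A group has property (LR) if each finitely generated subgroup is a retract of a subgroup of finite index. The next statement was conjectured for PCF rational maps in [FM], and proved there for quadratic polynomials.

**Theorem C.** *For a Thurston map $f$, the following are equivalent: $\mathrm{IMG}(f)$ has (LR); $\mathrm{IMG}(f)$ is virtually abelian; $f$ has Euclidean orbifold.*

The geometric iterated Galois group of a rational map is $\varprojlim\mathrm{Mon}(f^n)$. Its Hausdorff dimension is
$$\frac{d-1}{\log d!}\,\liminf_{n\to\infty}\,d^{-n}\log|\mathrm{Mon}(f^n)|.$$

**Theorem D.** *Let $f$ be a rational map of degree $d\ge2$ over a field of characteristic zero. Its geometric iterated Galois group has Hausdorff dimension zero if and only if $f$ is conjugate, over the algebraic closure, to a power, Chebyshev or Lattès map.*

Leung and Petsche [LP, Conjecture 2] conjecture the "only if" statement for arboreal Galois groups at non-exceptional base points in number fields. They note that the version for a generic base point is known for quadratic polynomials. Theorem D proves the generic version for all maps. We do not prove the version for specialized base points.

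### Method

Di Domenico, Fernández-Alcober and Gavioli [DFG] show that GGS-groups are weakly regular branch by taking commutators of elements whose supports meet in one subtree. They then spread the result over the tree, using surjectivity of the section maps.

We follow this plan, but we have no explicit recursion from which to read off supports. Instead we show that supports of virtually normal subgroups can be intersected by taking commutators, and that they separate points. The input is a rigidity statement derived from the Riemann–Hurwitz formula, in the spirit of Pakovich's genus bounds [Pa]. The use of a lattice of virtually normal subgroups is inspired by Wilson's structure lattice [W].

## 2. Peripheral elements

Let $f$ be a Thurston map and $G=\mathrm{IMG}(f)$. Let $\partial=X^{\mathbb N}$ be the boundary of the tree, with uniform probability measure $\mu$. Write $\xi_n$ for the prefix of length $n$ of a ray $\xi$, and $[v]$ for the cylinder of rays beginning with $v$.

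Groups act on the left, and subscripts denote stabilizers. The stabilizer of level $n$ is $\mathrm{St}(n)$. Define the section map $\varphi_v$ on $G_v$ by $g(vw)=v\,\varphi_v(g)(w)$, and put $Z_v=\ker\varphi_v$.

Bars denote closures in $\mathrm{Aut}(X^*)$. The compact group $\overline G$ is transitive on $\partial$. Each open subgroup has finitely many orbits, all clopen, and its Haar measure projects to the normalized restriction of $\mu$ on each orbit.

We use four standard facts. For the first two, see [N, Chapter 5].

**(F1)** With the usual labelling by connecting paths, $G$ is self-similar and level-transitive, and $\varphi_v(G_v)=G$. Indeed, for $|v|=n$ the map $\varphi_v$ is induced by the inclusion $S^2\setminus f^{-n}(P)\subset S^2\setminus P$, which is surjective on fundamental groups.

**(F2)** Loops around the points $p\in P$ give generators $g_p$ of $G$ whose product, in a suitable order, is $1$. Put $g_q=1$ for $q\notin P$. The cycles of $g_p$ on $X^n$ correspond to the points $q\in f^{-n}(p)$, and deleting the last letter corresponds to applying $f$. The cycle of $q$ has length $e=\deg(f^n,q)$. For $v$ in this cycle, $\varphi_v(g_p^e)$ is conjugate in $G$ to $g_q$.

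**(F3)** (Riemann–Hurwitz.) Let $Y$ be a finite transitive $G$-set, and let $c_p(Y)$ be the number of cycles of $g_p$ on $Y$. Then
$$\sum_{p\in P}\bigl(|Y|-c_p(Y)\bigr)\ge2|Y|-2.$$
Equality holds if $Y$ is a quotient of some $X^n$, since the associated covering surface is then a sphere.

**(F4)** Let $\Delta(n_1,\dots,n_r)=\langle x_1,\dots,x_r\mid x_i^{n_i},\,x_1\cdots x_r\rangle$, where $n_i\in\mathbb N\cup\{\infty\}$. This group is finite if $\sum(1-1/n_i)<2$, and virtually $\mathbb Z$ or $\mathbb Z^2$ if the sum is $2$. In these cases it is solvable, unless the entries different from $1$ are $2,3,5$, when it is $A_5$.

By (F2), $g_p$ has order $\nu(p)$. So if the orbifold is Euclidean, $G$ is solvable and virtually abelian.

Let $\ell_p(\xi)\in\mathbb N\cup\{\infty\}$ be the length of the $g_p$-orbit of $\xi\in\partial$. It is the increasing limit of the orbit lengths of the prefixes $\xi_n$. By (F2), $\xi$ determines a *backward orbit* $q_0=p,q_1,q_2,\dots$ with $f(q_{n+1})=q_n$. Moreover, if $v\in X^n$ lies in the cycle of $q$, there is $h\in G$ such that
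$$\ell_p(v\eta)=\deg(f^n,q)\,\ell_q(h\eta)\qquad(\eta\in\partial).\tag{1}$$

Put $\lambda_p=\int d\mu/\ell_p$. The numbers $c_p(X^n)/d^n$ decrease to $\lambda_p$, so (F3) gives
$$\sum_{p\in P}(1-\lambda_p)=2.\tag{2}$$

We need a refinement of (2). Let $Y$ be a quotient of the $G$-set $X^k$. For a cycle $w$ of $g_p$ on $Y$, let $O_w\subset\partial$ be its preimage. On $O_w$, each value of $\ell_p$ is infinite or a multiple of $|w|$. Put
$$\alpha_w=|Y|\int_{O_w}\frac{d\mu}{\ell_p}.$$
This is the mean of $|w|/\ell_p$ over $O_w$, so $0\le\alpha_w\le1$. Let $w$ range over the cycles of all the $g_p$, counted separately for each $p\in P$. By (F3) there are $(|P|-2)|Y|+2$ of them, and by (2) we have $\sum\alpha_w=(|P|-2)|Y|$. Hence
$$\sum_w(1-\alpha_w)=2.\tag{3}$$

**From here to the end of Section 6, $f$ has hyperbolic orbifold.**

Let $P^*\subset P$ be the set of $q$ such that $\ell_q$ is not almost everywhere constant. Put
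$$J_p=\{j\ge1:\mu(\mathrm{Fix}(g_p^j))>0\}.$$
Then $\ell_p\in J_p\cup\{\infty\}$ almost everywhere. Let $L$ be the normal closure in $G$ of all $g_p^j$ with $p\in P$ and $j\in J_p$. Put $\nu_0(p)=\gcd J_p$, or $\nu_0(p)=\infty$ if $J_p$ is empty. Each gcd is attained on a finite subset, so finitely many of these elements normally generate $L$.

**Lemma 1.**

(a) *$P^*\neq\emptyset$ and $f(P^*)\subset P^*$. Some $\ell_p$ is not a.e. equal to a locally constant function.*

(b) *The sets $\mathrm{Fix}(g_p^j)$, for $p\in P$ and $j\in J_p$, do not form a finite family of clopen sets.*

(c) *If $j\in J_p$, then $g_p^j\in Z_v$ for some $v$.*

(d) *$\sum_p(1-1/\nu_0(p))<2$, and $G/L$ is a quotient of the finite group $\Delta((\nu_0(p))_{p\in P})$.*

*Proof.* (a) Suppose that $\ell_p$ is a.e. constant. The constant is a limit of cycle lengths of $g_p$ on finite levels. If it is finite, all such lengths divide it, because cylinders have positive measure. So the constant is $\nu(p)$. If this held for every $p$, then (2) would make the orbifold Euclidean. Thus $P^*\ne\emptyset$.

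Forward invariance follows from (1). Hence $P^*$ contains a periodic cycle. For $p$ in this cycle, every $f^{-n}(p)$ meets $P^*$. By (1), every level has a cylinder on which $\ell_p$ is not a.e. constant.

(b) Almost everywhere, $\ell_p(\xi)=\inf\{j\in J_p:\xi\in\mathrm{Fix}(g_p^j)\}$. For a finite family of clopen sets this function would be locally constant, contrary to (a).

(c) At most one backward orbit of $p$ stays in $P$, since all its terms must be periodic. At most $j$ rays with that backward orbit are fixed by $g_p^j$, since on each level their prefixes lie in one cycle of length at most $j$. So some $\xi\in\mathrm{Fix}(g_p^j)$ has $q_n\notin P$ for some $n$. By (F2), $g_p^j\in Z_{\xi_n}$.

(d) We have $\ell_p\ge\nu_0(p)$ a.e. Hence $\lambda_p\le1/\nu_0(p)$, with strict inequality for $p\in P^*$. Apply (2) and (F4). ∎

## 3. Rigidity of the boundary action

**Proposition 2.** *Let $\xi\in\partial$. A closed subgroup of $\overline G$ containing $\overline L\cap\overline G_\xi$ either is open or fixes $\xi$.*

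*Proof.* Define $F_p(g)=\ell_p(g\xi)$ for $g\in\overline G$, and put
$$Q=\{h\in\overline G: F_p(gh)=F_p(g)\text{ for a.e. }g\text{ and all }p\in P\}.$$
This subgroup contains $\overline G_\xi$. It is closed, by continuity of translation in $L^1(\overline G)$ applied to the functions $1/F_p$.

**Step 1: a closed subgroup $H\ge\overline L\cap\overline G_\xi$ that is not open lies in $Q$.**

Let $F_p^H(g)$ be the length of the $g_p$-orbit of the coset $gH$. The group $H$ lies in open subgroups of arbitrarily large index, and orbit lengths can only decrease when $H$ is enlarged. Applying (F3) to these open subgroups gives
$$\sum_p\int_{\overline G}\bigl(1-1/F_p^H\bigr)\ge2.$$

For a.e. $g$, the number $j=F_p(g)$ is infinite or belongs to $J_p$. In the latter case $g^{-1}g_p^jg\in\overline L\cap\overline G_\xi\le H$. Thus $F_p^H\le F_p$ a.e. By (2), $\sum_p\int(1-1/F_p)=2$, so $F_p^H=F_p$ a.e. Since $F_p^H$ is right $H$-invariant, $H\le Q$.

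It remains to prove that $Q$ fixes $\xi$. Suppose that $|Q\xi|>1$. The sets $gQ\xi$ partition $\partial$; call them *classes*. A subset of $\partial$ is a union of classes exactly when its preimage under $g\mapsto g\xi$ is right $Q$-invariant.

Replace $f$ by an iterate $f^r$, and $X$ by $X^r$. This changes neither the boundary action nor the elements $g_p$. We may therefore assume that **every point of $f(P)$ is fixed by $f$.** By Lemma 1(a), $P^*$ contains a fixed point.

**Step 2: every fixed point $p\in P^*$ is critical.**

Otherwise the constant backward orbit $p,p,\dots$ corresponds to a single ray $\zeta$. By (1), $\ell_p$ is not a.e. constant on any neighbourhood of $\zeta$. Every other ray has a backward orbit that leaves $P$, so $\ell_p$ is constant near it.

Choose $g\in\overline G$ and $h\in Q$ with $g\xi=\zeta\ne gh\xi$. Then $F_p$ is constant on $Vgh$ for some open subgroup $V$. Hence it is a.e. constant on $Vg$. So $\ell_p$ is a.e. constant on the open set $V\zeta$, a contradiction.

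**Step 3: the classes are infinite.**

Let $p\in P^*$ be fixed by $f$, and put $m=\deg(f,p)\ge2$. For a ray $\eta$ with backward orbit $(q_n)$, put $\tau(\eta)=\sup\{n:q_n=p\}$. The set $\{\tau\ge n\}$ is a union of $m^n$ cylinders of level $n$, permuted cyclically by $g_p$.

If $\tau=\tau(\eta)$ is finite, then $q_{\tau+1}$ is not a fixed point, so $q_{\tau+2}\notin P$. Thus $\ell_p$ is constant on $[\eta_{\tau+2}]$, and
$$m^\tau\le\ell_p(\eta)\le d^2m^\tau.$$

Choose an integer $C$ with $2^{C-1}\ge d^2$. For $k\ge C$ put $S_{p,k}=\{\ell_p\ge m^{k-1}\}$. Then
$$\{\tau\ge k-1\}\subset S_{p,k}\subset\{\tau\ge k-C\},\tag{4}$$
and consequently
$$\int_{S_{p,k}}\frac{d\mu}{\ell_p}\le\Bigl(\frac md\Bigr)^{k-C}m^{1-k}\le d^{C-k}.\tag{5}$$

Outside $\{\tau\ge k-1\}$, the function $\ell_p$ is constant on cylinders of level $k$. So $S_{p,k}$ is a union of such cylinders. Its preimage in $\overline G$ is clopen and right $Q$-invariant up to null sets, hence exactly invariant. Thus $S_{p,k}$ is a union of classes.

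By (4), $\{\tau=\infty\}$ is also a union of classes. Identify it with $\mathbb Z_m=\varprojlim\mathbb Z/m^n\mathbb Z$ so that $g_p$ acts by adding $1$. The closure of $\langle g_p\rangle$ acts by all translations and permutes the classes. Therefore the class of $0$ is a subgroup. It is nontrivial and $\mathbb Z_m$ is torsion-free, so it is infinite.

**Step 4: a contradiction with (3).**

Let $Q_k=\langle Q,\overline G_{\xi_k}\rangle$ and $Y=\overline G/Q_k$. Then $Y$ is a quotient of $X^k$. By Step 3,
$$b_k:=d^k/|Y|=|Q_k\xi_k|\ge|Q\xi_k|\longrightarrow\infty.$$
Call a cycle $w$ of $g_p$ on $Y$ *irregular* if some cycle above it in $X^k$ corresponds to a point of $P^*$, and *regular* otherwise. The number $s$ of irregular cycles, over all $p\in P$, is at least $1$.

Suppose that $w$ is regular. By (1), $\ell_p$ agrees a.e. on $O_w$ with a function that is constant on cylinders of level $k$. The pullback of this function to $\overline G$ is locally constant and right $\overline G_{\xi_k}$-invariant. It is right $Q$-invariant almost everywhere, hence everywhere on its domain. So the function is constant on the fibres of $O_w\to w$. It is also $g_p$-invariant, so it is constant. Hence
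$$1-\alpha_w\in\{0,\tfrac12,\tfrac23,\tfrac34,\dots\}\cup\{1\}.$$
A finite sum of such numbers is nonnegative and lies in neither $(0,\frac12)$ nor $(1,\frac76)$.

Suppose that $w$ is irregular, with a cycle above it corresponding to $q\in P^*$. Then $\alpha_w>0$, since $\ell_p$ is not a.e. infinite on $O_w$. Also $p=f^k(q)=f(q)$ is a fixed point in $P^*$, and (4) shows that $O_w$ meets $S_{p,k}$. The set $S_{p,k}$ is $g_p$-invariant, and its preimage in $\overline G$ is right $Q_k$-invariant. So $O_w\subset S_{p,k}$. By (5),
$$0<\varepsilon:=\sum_{w\text{ irregular}}\alpha_w\le|P|\,d^C/b_k.$$

For large $k$ we have $\varepsilon<\frac16$. By (3), the sum of $1-\alpha_w$ over the regular cycles is $2-s+\varepsilon$. This number lies in $(1,\frac76)$ if $s=1$, lies in $(0,\frac16)$ if $s=2$, and is negative if $s\ge3$. Each case is impossible. ∎

## 4. Intersecting supports by commutators

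For $N\trianglelefteq G$ and $v\in X^k$, put $D^kN=\varphi_v(N\cap G_v)$. By (F1), this is a normal subgroup of $G$ that does not depend on $v$. We have $D^jD^kN=D^{j+k}N$ and
$$G/D^kN\cong G_v/(N\cap G_v)Z_v.\tag{6}$$

**Lemma 3.** *If $H\trianglelefteq G$ has finite index, then $L\le D^kH$ for all large $k$.*

*Proof.* For $M\trianglelefteq G$ of finite index and any vertex $v$,
$$[G:M]\ge[G_v:M\cap G_v]\ge[G_v:(M\cap G_v)Z_v]=[G:D^{|v|}M].$$
So $[G:D^kH]$ is eventually constant. For $M=D^kH$ with $k$ large, equality holds throughout, and $Z_v\le M$ for every $v$. Apply Lemma 1(c). ∎

A subgroup $N\le G$ is *virtually normal* if its normalizer has finite index. For such $N$, put
$$U(N)=\{\xi\in\partial:\overline N\xi\text{ is open}\}.$$
This set is invariant under an open subgroup of $\overline G$, so it is clopen. An orbit with nonempty interior is open. It follows that $U$ is monotone and is unchanged on passing to a virtually normal subgroup of finite index in $N$.

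**Lemma 4.** *Let $N$ be virtually normal. For all sufficiently long $v$ with $[v]\cap U(N)=\emptyset$, we have $N\cap G_v\le Z_v$. In particular, for large $k$ the group $N\cap\mathrm{St}(k)$ acts trivially outside $U(N)$, and $N$ is finite if $U(N)=\emptyset$.*

*If $1\ne N\trianglelefteq G$, then $U(N)=\partial$.*

*Proof.* Apply Lemma 3 to the normal core of the normalizer of $N$. For long $v$, the group $M=\varphi_v(N\cap G_v)$ is then normalized by $L$. For any $\eta$, the product $\overline M(\overline L\cap\overline G_\eta)$ is a closed subgroup, and the orbit of $\eta$ under it is $\overline M\eta$. By Proposition 2, this orbit is open or a point. If it is open, then $v\eta\in U(N)$. So $M=1$ when $[v]\cap U(N)=\emptyset$.

If $1\ne N\trianglelefteq G$, then $\overline N$ fixes no ray, because $\overline G$ is transitive. By Proposition 2, $\overline N\,\overline G_\xi$ is open for every $\xi$. ∎

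**Lemma 5.** *If $N$ and $M$ are normal in a subgroup of finite index in $G$, then*
$$U([N,M])=U(N)\cap U(M).$$

*Proof.* The inclusion $\subset$ follows from $[N,M]\le N\cap M$. Suppose that $\xi\in U(N)\cap U(M)$ but $\xi\notin U([N,M])$. For a long prefix $v$ of $\xi$, put
$$A=\overline{\varphi_v(N\cap G_v)},\qquad B=\overline{\varphi_v(M\cap G_v)}.$$
Both groups are transitive on $\partial$, since $[v]\subset\overline N\xi\cap\overline M\xi$. They commute by Lemma 4, and they are normalized by $L$ by Lemma 3. As $A$ commutes with a transitive group, it acts freely.

If $h\in L$ fixes $\eta$, then $h(a\eta)=(hah^{-1})\eta$ for $a\in A$. Thus $\mathrm{Fix}(h)=C_A(h)\eta$. The map $a\mapsto a\eta$ is a homeomorphism carrying Haar measure to $\mu$. So $\mathrm{Fix}(h)$ is either null, or clopen of measure $1/n$ for an integer $n$.

This applies to $h=g_p^j$ for $j\in J_p$. If $J_p\ne\emptyset$, we can therefore choose $i\in J_p$ maximizing $\mu(\mathrm{Fix}(g_p^i))$. For $j\in J_p$, the clopen sets $\mathrm{Fix}(g_p^i)\subset\mathrm{Fix}(g_p^{ij})$ have the same measure, so they are equal. Hence $\mathrm{Fix}(g_p^j)\subset\mathrm{Fix}(g_p^i)$, and
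$$\mathrm{Fix}(g_p^j)=\mathrm{Fix}\bigl(g_p^{\gcd(i,j)}\bigr).$$
Only finitely many sets occur, all clopen. This contradicts Lemma 1(b). ∎

In particular, $N'\ne1$ whenever $1\ne N\trianglelefteq G$. So $G$ is not virtually solvable.

**Proposition 6.** *$G$ is weakly branch.*

*Proof.* Let $\mathcal B$ be the family of all sets $U(N)$ with $N$ virtually normal. It contains $\partial$. It consists of clopen sets and is $G$-invariant, hence $\overline G$-invariant. It is closed under finite intersections: intersect two virtually normal subgroups with a finite-index subgroup normalizing both, and apply Lemma 5.

Let $\Phi(\xi)$ be the intersection of the members of $\mathcal B$ containing $\xi$. Then $\Phi(g\xi)=g\Phi(\xi)$, and
$$H=\{g\in\overline G:g\xi\in\Phi(\xi)\}=\{g\in\overline G:g\Phi(\xi)\subset\Phi(\xi)\}$$
is a closed submonoid of a profinite group. So it is a subgroup, and it contains $\overline G_\xi$.

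Suppose that $H$ is open. Then $H\ge\overline G_u$ for some prefix $u$ of $\xi$. It follows that $[u]\subset\Phi(\eta)$ for every $\eta\in[u]$. Thus every member of $\mathcal B$ that meets $[u]$ contains $[u]$.

For any word $w$, the set $U(Z_{uw})$ misses $[uw]$, so it misses $[u]$. Since $\varphi_u(Z_{uw})=Z_w$, we get $U(Z_w)=\emptyset$. By Lemma 4, every $Z_w$ is finite.

By Lemma 1(c), each $g_p^j$ with $j\in J_p$ now lies in a finite normal subgroup of some $G_w$. So it has finite order and its centralizer has finite index. Its fixed set is invariant under an open subgroup of $\overline G$, hence clopen. There are only finitely many such elements, contrary to Lemma 1(b).

By Proposition 2, $H$ therefore fixes $\xi$, so $\Phi(\xi)=\{\xi\}$. Let $v$ be a prefix of $\xi$. By compactness, there is a virtually normal $N$ with $\xi\in U(N)\subset[v]$. This $N$ is infinite. For large $k$, Lemma 4 gives $1\ne N\cap\mathrm{St}(k)\le\mathrm{rist}(v)$. ∎

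## 5. Proof of Theorem A(1)

We use the standard double commutator lemma [G]:
$$\text{if }N\trianglelefteq G\text{ moves }v,\text{ then }\mathrm{rist}(v)'\le N.\tag{7}$$
Indeed, if $g\in N$ moves $v$ and $a,b\in\mathrm{rist}(v)$, then $[a,b]=[[g,a],b]\in N$.

For $1\ne N\trianglelefteq G$, the orbits of $\overline N$ are open by Lemma 4. So for large $k$, each cylinder of level $k$ lies in one orbit, and $D^kN$ is level-transitive. Let $\delta(N)$ be the least $k$ for which $D^kN$ is level-transitive. Enlarging $N$ cannot increase $\delta(N)$.

By (7), every level-transitive normal subgroup contains
$$W=\prod_{x\in X}\mathrm{rist}(x)'.$$
By Proposition 6 and Lemma 5, $W$ and $W'$ are nontrivial normal subgroups. Put $c=\delta(W')$. For $k=\delta(N)$ we have $D^k(N')\ge(D^kN)'\ge W'$. Therefore
$$\delta(N')\le\delta(N)+c\qquad(1\ne N\trianglelefteq G).\tag{8}$$

For $v\in X^n$, put
$$R_n=\varphi_v(\mathrm{rist}(v))=\{g\in G:v*g\in G\}.$$
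These are nontrivial normal subgroups, independent of $v$. By self-similarity they decrease with $n$. Put $a_n=\delta(R_n)$.

If $k>a_n$, then $R_n$ moves a vertex $w$ of level $k$. By (7), $w*R_k'\le R_n$. Together with (8), this gives
$$R_k'\le R_{n+k}\quad\text{and}\quad a_{n+k}\le a_k+c\qquad\text{whenever }k>a_n.\tag{9}$$

First take $n=c+1$ and $k_0>a_n$. By (9), $a_{k_0+i(c+1)}\le a_{k_0}+ic$ for all $i\ge0$. So there is $k$ with $a_k+c<k$.

Fix this $k$. Induction using (9) gives $a_{jk}<k$ for all $j\ge1$. Hence $R_k'\le R_{(j+1)k}$ for all $j\ge1$, and
$$K:=\bigcap_nR_n\ge R_k'\ne1.$$
If $g\in K$ and $x\in X$, then $v*(x*g)=(vx)*g\in G$ for every word $v$. Thus $x*g\in K$, and $G$ is weakly regular branch over $K$. ∎

## 6. Normal subgroups and quotients

**Lemma 7.** *If $1\ne N\trianglelefteq G$, then $G/D^nN$ is isomorphic to a quotient of $G/L$ for all large $n$.*

*Proof.* Choose $k$ such that $M=D^kN$ is level-transitive. For $v\in X^j$ we have $G=MG_v$. So $MZ_v$ is normal in $G$, and it contains $Z_u$ for every $u\in X^j$.

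The group $L$ is normally generated by finitely many elements, each lying in some $Z_u$. Since $Z_u\le Z_{uw}$, we get $L\le MZ_v$ for large $j$. Finally, (6) gives
$$G/D^{j+k}N\cong G_v/(M\cap G_v)Z_v\cong G/MZ_v.\qquad∎$$

**Proof of Theorem A(2).** We use a commutator argument familiar from subdirect products [BHMS]. Let $1\ne N\trianglelefteq G$, and take $n$ as in Lemma 7. For $v\in X^n$ put
$$A_v=Z_v\cap\mathrm{St}(n),\qquad B=\bigcap_{v\in X^n}A_vN.$$
By (6) and Lemma 1(d), $Z_vN$ has finite index in $G$. So do $A_vN$ and the normal subgroup $B$.

The groups $A_v$ are normal in $\mathrm{St}(n)$ and have trivial intersection. Listing $X^n$ as $v_1,\dots,v_{d^n}$, we obtain
$$\gamma_{d^n}(B)\le[A_{v_1},\dots,A_{v_{d^n}}]\,N\le\Bigl(\bigcap_vA_v\Bigr)N=N.$$
Thus $B/N$ is nilpotent. ∎

**Proof of Theorem A(3).** We adapt the argument given for branch groups in [FM]. Let $1\ne N\trianglelefteq G$. Choose $n$ such that $D^nN$ has finite index and $N$ acts nontrivially on $X^n$. By (7), $N$ contains the nontrivial normal subgroup $E=\prod_{v\in X^n}v*R_n'$. By part (2), $N/E$ is finitely generated.

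Also by part (2), $G/R_n'$ is finitely presented, so $R_n'$ is the normal closure of a finite set. Since $D^nN$ has finite index, $R_n'$ is generated by the $D^nN$-conjugates of a finite set $F$.

For each $v\in X^n$, lift a finite generating set of $D^nN$ to $N\cap G_v$. These lifts and $v*F$ generate a subgroup of $N$ containing $v*R_n'$. So $E$ lies in a finitely generated subgroup of $N$, and $N$ is finitely generated. ∎

**Lemma 8.** *If $\mathrm{Mon}(f)$ is solvable, then so is $G/L$.*

*Proof.* Suppose not. By Lemma 1(d) and (F4), $G/L\cong A_5$. There are three points $p_2,p_3,p_5$ with $\nu_0(p_r)=r$, and $\nu_0=1$ elsewhere.

Let $Y$ be a primitive quotient of the $G$-set $X$, of size $n\ge2$. The group induced on $Y$ is solvable and primitive, hence affine. So $n$ is a power of a prime $s$, and every nontrivial element of this group fixes at most $n/s$ points.

The kernel of the action on $Y$ maps onto the simple group $G/L$. Hence so does a point stabilizer $G_y$. The cover associated with $Y$ is a sphere, so $G_y$ is generated by elements $x_w$ with product $1$. There is one for each cycle $w$ of each $g_p$ on $Y$, and it is conjugate to $g_p^{|w|}$.

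The image of $x_w$ in $G/L$ is trivial unless $p=p_r$ and $r\nmid|w|$. In that case its order divides $r$. Moreover, $\ell_p$ is then a.e. on $O_w$ infinite or divisible by $r|w|$, so $\alpha_w\le1/r$. By (3), the sum of $1-1/r$ over these cycles is at most $2$.

Since the $x_w$ generate $A_5$ modulo $L$, (F4) shows that each $g_{p_r}$ has exactly one cycle on $Y$ of length not divisible by $r$. Thus $n$ is coprime to $30$, so $s\ge7$. Also $c_{p_r}(Y)\le1+(n-1)/r$.

The equality in (F3) can be rewritten as
$$\sum_{r=2,3,5}\Bigl(1+\frac{n-1}r-c_{p_r}(Y)\Bigr)+\sum_{p\ne p_2,p_3,p_5}\bigl(n-c_p(Y)\bigr)=\frac{n-1}{30}.$$
All terms are nonnegative. A nonzero term of the second sum would be at least $3n/7$, which is too large. So these $g_p$ act trivially on $Y$.

If $g_{p_r}^r$ acted nontrivially, the number $t$ of points in $r$-cycles of $g_{p_r}$ would be at most $n/7$. Since $c_{p_r}(Y)\le1+t/r+(n-1-t)/(2r)$, the corresponding term of the first sum would be at least
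$$\frac{n-1-t}{2r}\ge\frac{6n/7-1}{10}>\frac{n-1}{30}.$$
So each $g_{p_r}^r$ acts trivially. The group induced on $Y$ is therefore a nontrivial solvable quotient of $\Delta(2,3,5)\cong A_5$, which is impossible. ∎

## 7. Proofs of Theorems B, C and D

**Proof of Theorem B.** Suppose that $G$ is just non-solvable. Then the orbifold is hyperbolic by (F4), and the proper quotient $\mathrm{Mon}(f)$ is solvable.

Conversely, suppose that the orbifold is hyperbolic and $\mathrm{Mon}(f)$ is solvable. We saw after Lemma 5 that $G$ is not solvable. Let $1\ne N\trianglelefteq G$, and use the notation of the proof of Theorem A(2).

The group $G/\mathrm{St}(n)$ embeds in an iterated wreath product of copies of $\mathrm{Mon}(f)$, so it is solvable. By Lemma 8, so is $G/L$. Let $r$ bound both derived lengths. For every $v\in X^n$, using (6) and Lemma 7, we get
$$G^{(r)}\le\mathrm{St}(n)\le G_v,\qquad G^{(2r)}\le Z_vN,\qquad G^{(3r)}\le Z_v^{(r)}N\le A_vN.$$
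Hence $G^{(3r)}\le B$. As $B/N$ is nilpotent, $G/N$ is solvable. ∎

**Proof of Theorem C.** A Euclidean orbifold gives a finitely generated virtually abelian group, and all such groups have (LR) [M, Corollary 4.3].

Suppose that the orbifold is hyperbolic and $G$ has (LR). The normal subgroup $K$ of Section 5 is finitely generated by Theorem A(3). So it is a retract of a subgroup of finite index. The kernel $M$ of the retraction satisfies $[M,K]\le M\cap K=1$. By Lemmas 4 and 5, $U(M)=\emptyset$ and $M$ is finite.

Thus $K$ has finite index, and $G$ is regular branch, hence branch. But no finitely generated branch group has (LR), by the first main theorem of [FM]. ∎

**Proof of Theorem D.** The map is defined over a finitely generated field, which embeds in $\mathbb C$. Geometric monodromy groups are unchanged by extension of algebraically closed fields. So we may work over $\mathbb C$. There are three cases.

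*The map is PCF with Euclidean orbifold.* By (F4), $\mathrm{Mon}(f^n)$ has a two-generated abelian subgroup of bounded index. Its exponent divides $(d!)^n$. So $\log|\mathrm{Mon}(f^n)|=O(n)$ and the dimension is zero, as was already shown in [LP].

*The map is PCF with hyperbolic orbifold.* Let $K$ be as in Section 5, and choose a level $m$ on which it acts nontrivially. Since $G$ contains $\prod_{v\in X^n}v*K$, we have $|\mathrm{Mon}(f^{n+m})|\ge2^{d^n}$. So the dimension is positive.

*The map is not PCF.* Let $V_n$ be the set of critical values of $f^n$. We have $V_n\subset V_{n+1}=V_1\cup f(V_n)$. Every inclusion is strict, since otherwise the postcritical set would be finite.

A loop around a point $p\in V_{n+1}\setminus V_n$ gives a nontrivial $\sigma\in\mathrm{Mon}(f^{n+1})$ that fixes level $n$. It moves children of at most $2d-2$ vertices of that level, namely those corresponding to $f^{-n}(p)\cap V_1$.

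By transitivity, we can choose conjugates $\sigma_1,\dots,\sigma_r$ of $\sigma$, with $r\ge d^n/(2d-2)$, such that each moves a vertex fixed by all the earlier ones. The subgroups $\langle\sigma_1,\dots,\sigma_i\rangle$ increase strictly. Hence $|\mathrm{Mon}(f^{n+1})|\ge2^{d^n/(2d-2)}$, and the dimension is positive. ∎
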